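\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dist}{dist}

\title{On the absence of unbounded components in critical\\
excursion sets of smooth Gaussian random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

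\begin{document}
\maketitle

\begin{abstract}
The excursion sets of a smooth stationary Gaussian field have an unbounded
component below a critical level, and none above it. We prove that there is
none at the critical level itself, in every dimension $d\ge3$, for the
Bargmann--Fock field and for all moving averages with a nonnegative kernel
that decays rapidly in space and in frequency. No symmetry is needed. The proof
represents the saddle points near the level as independent edges in a random
environment, and controls this environment by a variance inequality for
monotone functionals of the connected components.

\medskip\noindent
\emph{AMS classification.} Primary 60G60, 60K35; secondary 60G15.

\noindent
\emph{Key words.} Gaussian field, excursion set, connected component,
critical level, Bargmann--Fock field.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $X=(X(x),\,x\in\R^d)$ be a smooth, centered, stationary Gaussian field, and
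for a level $u$ put
\[
 \theta(u)=P\bigl(0\text{ lies in an unbounded component of }\{X>u\}\bigr),
 \qquad u_c=\sup\{u:\theta(u)>0\}.
\]
Adler, Moldavskaya and Samorodnitsky \cite{AMS} asked how likely two points of
$\{X>u\}$ are to lie in one component, and found the logarithmic asymptotics of
this probability as $u\to\infty$. At a fixed level, the first thing to decide is
whether the probability vanishes as the points move apart. It does when
$\theta(u)=0$, and so for all $u>u_c$. In this paper we treat the level $u_c$. We
prove that $\theta(u_c)=0$ for a class of fields in dimension $d\ge3$ that contains
the Bargmann--Fock field, whose covariance $e^{-|x|^2/2}$ provides the leading
example of \cite{AMS}.

That $u_c$ is finite for weakly correlated fields goes back to Molchanov and
Stepanov \cite{MS}; see also \cite{Mu}. In the plane the Bargmann--Fock field has
$u_c=0$ and $\theta(0)=0$ \cite{Al,BG,RV}. For $d\ge3$ it has $u_c>0$
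\cite{DRRV}, the transition is sharp \cite{Se1}, and the unbounded component is
unique \cite{Se2}. As far as we know, the behavior at $u_c$ has remained open in
every dimension $d\ge3$.

The same question for independent percolation on $\Z^d$ was settled only
recently. Kozma and Nitzan \cite{KN} reduced it to a correlation inequality,
which was proved in \cite{Le,OA}. Wu and Yang \cite{WY} then gave a direct
proof, and theirs is the work closest to ours. We take from it a separation
inequality, the bisection in which that inequality is used, and the final
counting argument. These proofs rely on independent variables, each of which
merges the clusters that it touches and does nothing else. A smooth field has
no such variables. Raising it near one saddle point raises it at others, and an
analytic field cannot be modified locally at all.

We therefore condition on an environment so rich that what is left of the field
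is exactly an independent bond percolation, on a graph whose edges are saddle
points. The difficulty is then that the interface between two large components
is a rare event, which may seek out the places where the environment is
unfavorable. We exclude this by a covariance inequality. Its error term is the
variance of a functional that counts disconnected pairs at a much shorter
distance, and this variance is in turn bounded by the second moment of the
interfaces at that distance. The result is a closed recursion between scales.

Section \ref{sec:prelim} fixes the class of fields and moves the problem to a
torus. The main theorem is in Section \ref{sec:main}, together with the properties
of the environment that it requires. Section \ref{sec:edges} collects two
inequalities for independent edges, and Section \ref{sec:scales} contains the
recursion. The environment is constructed in Section \ref{sec:switch}, and the
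variance inequality is proved in Section \ref{sec:var}.

\section{Some preliminaries}\label{sec:prelim}

Throughout, $d\ge3$ and $X=q*W$, where $W$ is white noise on $\R^d$ and
$q\not\equiv0$ is a continuous function satisfying
\begin{equation}\label{eq:ass}
 0\le q(x)\le Ce^{-c|x|},\qquad |\hat q(\xi)|\le Ce^{-c|\xi|^{c}}
\end{equation}
for some $c,C>0$. All derivatives of $q$ are then bounded and, by interpolation,
decay exponentially. After a translation and a dilation we may assume that
$q\ge c$ on $[-1,1]^d$, and that for some $a>0$ all derivatives of order at most
$d+5$ are $O(e^{-2a|x|})$.

We call the points of $\Z^d$ \emph{markers}. Two markers are in the same
\emph{class} if they are equal or lie in the same component of $\{X>u\}$. For a
cube $A\subset\Z^d$ centered at the origin, let
\[
 \theta_A(n,u)=P(A\text{ meets a class with at least }n\text{ markers}).
\]
Constants $c,C$ may change from line to line, and may depend on $q$, $d$, $A$ and
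an upper bound for $|u|$. The integer $n$ is always large in terms of these.

We will work on the torus $(\R/L\Z)^d$, $L=n^3$, with the field
\[
 f(x)=-u+h^{d/2}\sum_{j\in h\Z^d/L\Z^d}W_j\,q_L(x-j).
\]
Here $q_L$ is the periodization of $q$, the $W_j$ are independent standard
normals, and $h=\lceil\log n\rceil^{-C_*}$ for a sufficiently large integer
constant $C_*$. The set $\{f>0\}$ induces a partition $\Pi=\Pi(f)$ of the $L^d$
markers of the torus into classes. The class of $x$ is $C_x$. The \emph{cell} of
a marker $z$ is $Q_z=z+[0,1)^d$. For a set $I$ of markers, $f_I$ denotes the part
of the above sum with $j\in\bigcup_{z\in I}Q_z$.

\begin{lemma}\label{lem:jets}
There is a constant $R_0$ such that, whenever $I$ contains all markers within
distance $R_0$ of $x$ or $x'$, the following hold.
\begin{itemize}
\item[\rm(i)] The covariance matrix of $(\partial^\alpha f_I(x),\,|\alpha|\le4)$ is
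bounded below by $c$.
\item[\rm(ii)] The covariance matrix of $(f_I(x),\nabla f_I(x),f_I(x'),\nabla f_I(x'))$
is bounded below by $c\min(1,|x-x'|)^6$.
\end{itemize}
\end{lemma}

\begin{proof}
The spectral density of $X$ is positive near the origin, so any finite family of
distinct derivatives of $X$, at one or more points, is nondegenerate. The
covariances in question converge uniformly to those of $X$ as $R_0,n\to\infty$.
This gives (i). By compactness and the decay of correlations, it also gives (ii)
for $|x-x'|$ bounded below, after enlarging $R_0$.

Let now $|x-x'|$ be small, and let $e\in\R^{2d+2}$ be a unit vector. There is a cubic
polynomial whose values and gradients at $x,x'$ are given by $e$, and whose
coefficients around $x$ are $O(|x-x'|^{-3})$. By (i), some function in the reproducing
kernel Hilbert space of $f_I$, of norm $O(|x-x'|^{-3})$, agrees with this polynomial
to order four at $x$. By Taylor's formula its values and gradients at $x,x'$ are
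$e+O(|x-x'|)$. Hence the variance in the direction $e$ is at least $c|x-x'|^6$.
\end{proof}

\begin{lemma}\label{lem:torus}
For $n\le n'\le 2n^{1.1}$, the probability that $A$ meets a class of $\Pi$ with at
least $n'$ markers differs from $\theta_A(n',u)$ by at most $n^{-1/2}$.
\end{lemma}

\begin{proof}
Let $R=n^2$. For either field, the number of components meeting a cell is at most
the number of critical points of the restrictions of the field to the faces, of all
dimensions, of the cell. This number has bounded mean, by Lemma \ref{lem:jets} and
the Kac--Rice formula \cite[Chapter 11]{AT}. Suppose that each marker whose component
has diameter at least $R/2$, and fewer than $n'$ markers, sends mass $1/n'$ to every
cell met by that component. Equating the mean masses sent and received shows that a
marker is of this kind with probability at most $Cn'/R$. Up to this error, each of the
two probabilities is therefore that of an increasing event in the ball $B(0,R)$: some
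marker of $A$ is joined in the ball to $n'$ markers or to the boundary.

Take $W_j$ to be the coefficients of $W$ in the orthonormal system of sinc functions
with mesh $h$. By Poisson summation and \eqref{eq:ass}, the field $X-u-f$ and its
derivatives up to order $d$ have standard deviation at most
$C(e^{-ch^{-c}}+e^{-cL})$ on $B(0,2R)$. By the Sobolev inequality,
$|X-u-f|\le n^{-2d}$ on $B(0,R)$ with probability at least $1-n^{-1}$. Finally, a
multiple of $q*\one_{B(0,2R)}$ of Cameron--Martin norm $Cn^{-d}$ exceeds $n^{-2d}$ on
$B(0,R)$. So changing the level by $n^{-2d}$ changes the probability of an increasing
event in this ball by at most $Cn^{-d}$.
\end{proof}

A function of $\Pi$ is \emph{increasing} if merging two classes never decreases it.
Since $q\ge0$, such functions increase in each $W_j$, and any two of them are positively
correlated by the Harris inequality \cite{Ha}. A \emph{cluster functional} is a
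decreasing function $H$ of $\Pi$ with $|H|\le L^d$. For a class $C$, let $w(C)$ be the
largest drop in $H$ that can be caused by merging $C$ with one other class, and put
\[
 \cK(H)=1+E\sum_{C\in\Pi}w(C)^2 .
\]

\section{The basic continuity result}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $d\ge3$ and let $X=q*W$, with $q$ satisfying \eqref{eq:ass}. Then the set
$\{u:\theta(u)>0\}$ is open. In particular, with probability $1$ all components of
$\{X>u_c\}$ are bounded.
\end{theorem}

We deduce this from the following finite size statement, in which it matters that
the threshold for $n$ is locally uniform in $u$.

\begin{theorem}\label{thm:finite}
For every cube $A$ and every $u_0>0$ there is $N$ such that, for $n\ge N$ and
$|u|\le u_0$,
\[
 \theta_A(n,u)\ge1-10^{-16}\quad\Longrightarrow\quad
 \theta_A(\lceil n^{1.1}\rceil,u)\ge\theta_A(n,u)-n^{-1/50}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
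Suppose that $\theta(u)>0$. By the mass transport bound in the proof of Lemma
\ref{lem:torus}, an unbounded component containing the origin almost surely contains
infinitely many markers. Since $X$ is mixing, we can choose $A$ so that
$\inf_n\theta_A(n,u)>1-10^{-17}$. Apply Theorem \ref{thm:finite} with $u_0=|u|+1$, and
take $n_0\ge N$ so large that the sequence $n_{i+1}=\lceil n_i^{1.1}\rceil$ satisfies
$\sum_in_i^{-1/50}<10^{-17}$. Paths are compact, so
$\theta_A(n_0,u')\to\theta_A(n_0,u)$ as $u'\downarrow u$. Hence
$\theta_A(n_0,u')>1-10^{-17}$ for some $u'\in(u,u+1)$. By induction
$\theta_A(n_i,u')>1-2\cdot10^{-17}$ for all $i$, and so $\theta(u')>0$.

Thus $\theta(u_c)=0$. Every component contains a rational point, and the last
statement follows by stationarity.
\end{proof}

\begin{example}
The kernel $q(x)=(2/\pi)^{d/4}e^{-|x|^2}$ gives the Bargmann--Fock field. The theorem
also applies to $q(x)=\prod_i(\cosh x_i)^{-1}$, to nonnegative compactly supported
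kernels in a Gevrey class, and to finite sums of translates of such kernels.
\end{example}

\begin{remark}
The function $\theta$ is a decreasing limit of the probabilities of reaching distance
$R$, which are continuous in $u$. It is therefore upper semicontinuous, and Theorem
\ref{thm:main} gives $\theta(u)\to0$ as $u\uparrow u_c$. The theorem also shows that, at
the level $u_c$, the connection probability studied in \cite{AMS} tends to zero as the
two points move apart. Our proof uses both the positivity and the decay of $q$. It does
not cover random waves or strongly correlated fields.
\end{remark}

Most of what we need to know about the field in order to prove Theorem
\ref{thm:finite} is contained in the next proposition. The important point is that the
second bound in (iii) is much smaller than any power of $\log n$.

\begin{proposition}\label{prop:env}
On an extension of the probability space of $f$ there is a $\sigma$-field $\cE$ with the
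following properties.
\begin{itemize}
\item[\rm(i)] Given $\cE$, the partition $\Pi$ is induced by independent bond percolation
on a finite graph whose vertices include the markers.
\item[\rm(ii)] If $Y,Y'$ are increasing functions of $\Pi$, then
$\cov(E[Y|\cE],E[Y'|\cE])\ge0$.
\item[\rm(iii)] For every cluster functional $H$,
\[
 \var H\le C(\log n)^2\cK(H),\qquad \var E[H|\cE]\le C(\log\log n)^2\cK(H).
\]
\end{itemize}
\end{proposition}

\section{Two inequalities for independent edges}\label{sec:edges}

In this section we consider independent bond percolation on a finite graph, possibly
with multiple edges. The first lemma is the separation inequality of Wu and Yang
\cite[(3.1)]{WY}. We need it for a general increasing family of pairs of clusters. Their
proof covers this case, and we reproduce it for completeness.

\begin{lemma}\label{lem:WY}
Let $T,S$ be sets of vertices. Let $\mathfrak F$ be a family of pairs $(Y,Y')$ of vertex
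sets, both meeting $T$, which is closed under enlarging $Y$ or $Y'$. Let $D$ be the event
that some pair of distinct clusters belongs to $\mathfrak F$, and let $V$ be the event
that $S$ is not connected to $T$. Then
\[
 P(D\cap V)\le P(V)^{1/3}P(D).
\]
\end{lemma}

\begin{proof}
Let $g\ge0$ be a function on vertex sets. With maxima over pairs of distinct clusters in
$\mathfrak F$, and $\max\emptyset=0$, put
\[
 J=\one_V\max g(Y)g(Y'),\qquad K=\max\bigl(g(Y)^2\vee g(Y')^2\bigr).
\]
We show that $EJ\le P(V)^{1/3}EK$ for all $g$, by induction on the number of edges with a
nondegenerate law. The lemma is the case $g=1$. The claim is clear if $P(V)\in\{0,1\}$.
Otherwise, some edge $e$, open with probability $p\in(0,1)$, has an endpoint joined to
$S$ by surely open edges. Let the subscripts $-$ and $+$ mean that $e$ is closed or open,
and put $\alpha^3=P(V_-)/P(V)$ and $\beta^3=P(V_+)/P(V)$. Then $\beta\le1\le\alpha$ and
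$(1-p)\alpha^3+p\beta^3=1$. Define $J',K'$ by dividing $g$ by $\alpha$ on the sets that
contain an endpoint of $e$.

On $V_-$, at most one member of a pair contains an endpoint of $e$. On $V_+$ neither does,
and $J_-=J'_-=J_+$. Moreover, a member of a pair that contains no endpoint of $e$ is still
a member of a pair after $e$ is opened. Therefore
\[
 J_-\le\alpha J'_--(\alpha-1)J_+,\qquad \alpha^2K'_-\le K_-+(\alpha^2-1)K_+ .
\]
Since $(1-p)\alpha\le1$, the induction hypothesis gives
\[
 P(V)^{-1/3}EJ\le(1-p)EK_-+\bigl\{(1-p)(\alpha^2-1)+(1-(1-p)\alpha)\beta\bigr\}EK_+ .
\]
The expression in braces equals
$p-(1-\beta)(\alpha-1)(\alpha-\beta^2)/(\alpha^2+\alpha\beta+\beta^2)$, which is at most $p$.
\end{proof}

The second lemma is a weighted form of the inequality of Aizenman, Kesten and Newman
\cite{AKN}. The use of random marks follows Hutchcroft \cite{Hu}.

\begin{lemma}\label{lem:AKN}
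Suppose that there are at most $N\ge16$ edges, each open with probability $1/2$. Let
$U_e\ge0$ be deterministic, and let each cluster $C$ have a weight $w(C)\ge0$, which may
depend on the whole configuration. Then
\[
 E\sum_{e}U_e\min\bigl(w(C),w(C')\bigr)
 \le C\Bigl(\log\log N\cdot\sum_eU_e^2\cdot E\sum_Cw(C)^2\Bigr)^{1/2},
\]
where the sum on the left is over the edges whose endpoints lie in distinct clusters $C,C'$.
\end{lemma}

\begin{proof}
Normalize $\sum U_e^2=1$. The edges with $U_e<1/N$ contribute at most
$(E\sum w(C)^2)^{1/2}$, so we may set their weights to zero. Let $\mu(C)$ be the sum of
$U_e^2$ over the edges touching $C$. Let $T(C)$ be the sum of $U_e$ over the edges from $C$
to other clusters $C'$ with $\mu(C')\ge\mu(C)$. The left side is at most $E\sum_Cw(C)T(C)$,
and
\[
 \sum_CT(C)^2=\sum_eU_e^2\sum_{C\text{ touching }e}T(C)^2/\mu(C),
\]
with $0/0=0$. So it suffices to show that $E[T(C_o)^2/\mu(C_o)]\le C\log\log N$ for the
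cluster $C_o$ of any vertex $o$. The nonzero values of $\mu$ lie in $O(\log N)$ dyadic
intervals, so this follows from
\begin{equation}\label{eq:akn}
 P\bigl(s\le\mu(C_o)<2s,\ T(C_o)\ge x\sqrt s\bigr)\le Ce^{-cx^2},\qquad s,x>0.
\end{equation}
Mark each vertex $v$ independently with probability $1-\exp(-\sum_{e\ni v}U_e^2/s)$, and
let $\Gamma$ be the union of the clusters that carry a mark. On the event in
\eqref{eq:akn}, the cluster $C_o$ is unmarked with conditional probability at least
$e^{-4}$, and each cluster counted in $T(C_o)$ is marked with conditional probability at
least $1/2$. Hence, with conditional probability at least $e^{-4}/3$, the cluster $C_o$ is
unmarked and the edges between $C_o$ and $\Gamma$ have total weight at least $x\sqrt s/4$.
These edges are closed, so that, with $\eta_e$ the state of $e$, their weight is
\[
 \sum_{e\text{ touching }C_o}U_e(1-2\eta_e)
 -\sum_{e\text{ touching }C_o\text{ but not }\Gamma}U_e(1-2\eta_e).
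\]
The first sum is a value of the martingale obtained by exploring $C_o$. The second is a value
of the one obtained by exploring $C_o$ after $\Gamma$. Both are reached before the sum of the
squared increments exceeds $2s$. Azuma's inequality now gives \eqref{eq:akn}.
\end{proof}

\section{From one scale to the next}\label{sec:scales}

In this section we prove Theorem \ref{thm:finite}, assuming Proposition \ref{prop:env}. Call
a class \emph{large} if it has at least $n$ markers, and put $\delta=10^{-7}$. By Lemma
\ref{lem:torus} we may assume that
\begin{equation}\label{eq:hyp}
 P(A\text{ meets no large class of }\Pi)\le\delta^2/20 .
\end{equation}
Let $k$ be a power of $2$ between $(\log n)^{1/10}$ and $2(\log n)^{1/10}$.

For $y\in\Z^d$ and sets $C,C'$ of markers, let $v_y(C,C')$ be the number of $x$ such that one
of $x,x+y$ is in $C$ and the other is in $C'$. This measures the interface between $C$ and
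$C'$. With the sum over unordered pairs of distinct classes, and with extrema over
$\|y\|_\infty\le r$, put
\[
 S_y=E\sum_{\{C,C'\}}v_y(C,C')^2,\qquad S(r)=L^d+\max S_y,
\]
\[
 \tau(r)=\min P(C_0=C_y),\qquad D(r)=\max P(C_0\ne C_y,\text{ both large}).
\]
We will also use
\[
 N_y=\sum_x\one\{C_x\ne C_{x+y}\},\qquad
 Y_x=v_y(C_x,C_{x+y})\one\{C_x\ne C_{x+y}\}.
\]
Merging $C$ and $C'$ lowers $N_y$ by exactly $v_y(C,C')$. The only merger that lowers $Y_x$ is
that of $C_x$ and $C_{x+y}$. It follows that
\begin{equation}\label{eq:Y}
 Y_x-N_y\text{ is increasing},\qquad \sum_xEY_x=S_y,\qquad \cK(N_y)\le2S(\|y\|_\infty).
\end{equation}
Similarly, if $H$ is a cluster functional whose drop at a merger is bounded by a sum of $m$
terms $v_{y'}(C,C')$ with $\|y'\|_\infty\le r$, then $\cK(H)\le2m^2S(r)$. Finally, if $Y-H$ is
increasing and $\cG$ is an increasing event, the Harris inequality gives
\begin{equation}\label{eq:harris}
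 P(\cG)\,EY\le E[Y\one_\cG]+\cov(H,\one_{\cG^c}).
\end{equation}

We start with some crude bounds.

\begin{lemma}\label{lem:crude}
We have $\tau(1)\ge c$ and $S(1)\le C(\log n)^2L^d$. For every integer $r\ge1$,
\begin{align}
 \tau(kr)\ge\tau(r)^k,\qquad S(kr)&\le Ck^2(\log n)^4\tau(r)^{-2k}S(r),\label{eq:crude}\\
 \tau(r)D(r)&\le C(\log n)^2\bigl(S(r)/(nL^d)\bigr)^{1/2}.\label{eq:twoarm}
\end{align}
\end{lemma}

\begin{proof}
For $\|y\|_\infty\le1$, let $Z_x$ be the minimum of $f$ on the segment $[x,x+y]$, truncated to
$[0,1]$. A Cameron--Martin shift shows that $EZ_x\ge c$, and so $\tau(1)\ge c$. The Gaussian
Poincar\'e inequality gives $\var\sum_xZ_x\le CL^d$. Since $Y_xZ_x=0$, the Harris inequality
gives $cS_y\le-\cov(N_y,\sum_xZ_x)$. Proposition \ref{prop:env}(iii) yields the bound on $S(1)$.

For $\|y\|_\infty\le kr$, go from $x$ to $x+y$ in $k$ steps of size at most $r$. Let $\cG_x$ be the
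event that all markers visited are in one class. Then $P(\cG_x)\ge\tau(r)^k$, $Y_x\one_{\cG_x}=0$
and $\cK(\sum_x\one_{\cG_x^c})\le2k^2S(r)$. Summing \eqref{eq:harris} over $x$ gives
$\tau(r)^kS_y\le Ck(\log n)^2(S(kr)S(r))^{1/2}$, and hence \eqref{eq:crude}.

For \eqref{eq:twoarm}, let $H=\sum_C\min(|C|/n,1)$. Here $w(C)\le\min(|C|/n,1)$, so that
$\cK(H)\le2L^d/n$. Merging two large classes lowers $H$ by $1$. We may thus apply
\eqref{eq:harris} to the indicator that $C_x$ and $C_{x+y}$ are distinct and large, with
$\cG=\{C_x=C_{x+y}\}$. Sum over $x$ and use Proposition \ref{prop:env}(iii) once more.
\end{proof}

At most scales, \eqref{eq:crude} can be greatly improved. For $r=k^t$, $t\ge1$, let $\chi_r(x)$
be the proportion of markers $z\in x+[0,r/8)^d$ for which $z+A$ meets no large class. Call $r$
\emph{quiet} if
\[
 E\bigl(\chi_r(y)-\chi_r(0)\bigr)^2\le k^{-3}\qquad\text{for all }\|y\|_\infty\le r/4 .
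\]
The left side is at most $C\int\min(r|\xi|,1/(r|\xi|))^2F(d\xi)$, where $F$ is the spectral measure,
on $[-\pi,\pi]^d$, of the stationary indicators being averaged. Its mass is at most $1$. The sum of
these bounds over $r=k^t$ is bounded, so all but $Ck^3$ of these scales are quiet.

\begin{lemma}\label{lem:step}
If $r=k^t$ is quiet and $D(r)\le n^{-1/20}$, then
\[
 S(kr)\le k^{2.1}\max\bigl\{S(r),(\log n)^4S(k)\bigr\}.
\]
\end{lemma}

\begin{proof}
Fix $y$ with $\|y\|_\infty\le kr$, and let $J=\lceil(\log k)^2\rceil$. Put
$y_i=\lfloor iy/(8k)\rfloor$, coordinatewise. Given markers $z_1,\dots,z_J\in[0,r/8)^d$, we call
the $J$ cubes $y_i+z_l+A$ the $i$th \emph{group}, for $0<i<8k$. The $0$th group is $A$, and the
$(8k)$th is $\{y\}$. Markers in equal or consecutive groups differ by at most $r$ in each coordinate.

Let $\cG$ be the increasing event that a single class meets $A$, and meets at least $(1-\delta)J$
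cubes of the $i$th group for every $0<i<8k$. If $\cG$ fails, then one of three things happens:
$A$ meets no large class; two distinct large classes meet equal or consecutive groups; or, in some
group, more than $\delta J$ cubes meet no large class. The first has probability at most
$\delta^2/20$, and the second at most $CkJ^2D(r)$. If the $z_l$ are chosen independently and uniformly,
Hoeffding's inequality bounds the probability of the third by
\[
 P(\chi_r(0)>\delta/3)+P\Bigl(\max_i|\chi_r(y_i)-\chi_r(0)|>\delta/3\Bigr)+8ke^{-cJ}
 \le\frac{3\delta}{20}+\frac Ck .
\]
We can therefore fix the $z_l$ so that $P(\cG^c)\le\delta/2$.

Let $\cG_x$ be the translate of $\cG$ by $x$, and $H=\sum_x\one_{\cG_x^c}$. Suppose that merging $C$
and $C'$ causes $\cG$ to occur. Then each of the groups $0,\dots,8k-1$ meets $C$ or $C'$, and each of
$C,C'$ meets one of these groups. So $C$ and $C'$ meet equal or consecutive groups. Consequently,
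\begin{equation}\label{eq:KH}
 \cK(H)\le Ck^2J^4S(r).
\end{equation}
It is the smaller scale $r$ that appears here, and this is the reason for the choice of $\cG$.

Next, let $O_x$ be the event that $x+A$ lies in one class, and $Y'_x=Y_x\one_{O_x}$. Since
$P(O_x)\ge c$, \eqref{eq:harris} gives
\begin{equation}\label{eq:one}
 cS_y\le\sum_xEY'_x+C(\log n)^2\bigl(S(kr)S(k)\bigr)^{1/2}.
\end{equation}
We split $EY'_x$ according to the event $B_x=\{P(\cG_x^c|\cE)>\delta\}$. The function $Y'_x-N_y$ is
increasing, so Proposition \ref{prop:env}(ii) gives
\[
 \delta E[Y'_x\one_{B_x}]\le E\bigl[Y'_xP(\cG_x^c|\cE)\bigr]
 \le\frac\delta2EY'_x+\cov\bigl(E[N_y|\cE],P(\cG_x^c|\cE)\bigr).
\]
Summing over $x$, and using \eqref{eq:Y}, \eqref{eq:KH} and Proposition \ref{prop:env}(iii), we obtain
\begin{equation}\label{eq:two}
 \sum_xE[Y'_x\one_{B_x}]\le\frac12\sum_xEY'_x+CkJ^2(\log\log n)^2\bigl(S(kr)S(r)\bigr)^{1/2}.
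\end{equation}

Now condition on $\cE$, take $x=0$, and suppose that $B_0$ fails. For $0<i<8k$, the $i$th group then has
a cube $A_i$ that is connected to $A$ with conditional probability at least $1-2\delta$. Put $A_0=A$ and
$A_{8k}=\{y\}$. For $s\ge0$, let $D_{i,i'}$ be the event that
\[
 A\subset C_0\ne C_y,\qquad v_y(C_0,C_y)>s,\qquad C_0\cap A_i\ne\emptyset,\qquad C_y\cap A_{i'}\ne\emptyset .
\]
By Proposition \ref{prop:env}(i), Lemma \ref{lem:WY} applies to this event, with $T=A\cup\{y\}$ and
$S=A_m$, $m=(i+i')/2$. On $D_{i,i'}\setminus V$ the cube $A_m$ meets $C_0$ or $C_y$, and so
\[
 \bigl(1-(2\delta)^{1/3}\bigr)P(D_{i,i'}|\cE)\le P(D_{i,m}|\cE)+P(D_{m,i'}|\cE).
\]
Bisecting $\log_2(8k)$ times gives $P(D_{0,8k}|\cE)\le(8k)^{1/100}\sum_iP(D_{i,i+1}|\cE)$. Integrate over
$s$, and argue in the same way for every $x$. With $z,z'$ ranging over markers in consecutive groups, we find
\begin{align}
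 \sum_xE[Y'_x\one_{B_x^c}]
 &\le(8k)^{1/100}\sum_{z,z'}\sum_xE\bigl[Y_x\one\{x+z\in C_x,\ x+z'\in C_{x+y}\}\bigr]\notag\\
 &\le(8k)^{1/100}\sum_{z,z'}E\sum_{\{C,C'\}}v_y(C,C')v_{z'-z}(C,C')\notag\\
 &\le Ck^{1.01}J^2\bigl(S(kr)S(r)\bigr)^{1/2}.\label{eq:three}
\end{align}
Both $J$ and $\log\log n$ are $k^{o(1)}$. The lemma follows from \eqref{eq:one}--\eqref{eq:three} on taking
the maximum over $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We claim that there is a constant $\tau_0>0$ such that, for all $r=k^t\le n^{2/5}$,
\[
 S(r)\le e^{Ck^4}r^{2.1}L^d,\qquad D(r)\le n^{-1/20},\qquad\tau(r)\ge\tau_0 .
\]
This holds for $r=1$ by Lemma \ref{lem:crude}. Suppose that it holds at all scales below $r$. Use Lemma
\ref{lem:step} at the quiet ones, and \eqref{eq:crude} at $1$ and at the at most $Ck^3$ others. Each use of
\eqref{eq:crude} costs a factor $e^{Ck}$, so the first bound holds at $r$. Since $e^{Ck^4}=n^{o(1)}$,
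$r^{2.1}\le n^{0.84}$ and $\tau(r)\ge\tau_0^k$, the second bound follows from \eqref{eq:twoarm}. By the Harris
inequality and \eqref{eq:hyp}, $\tau(r)\ge(2|A|)^{-2}-D(r)$, which gives the third.

Take the largest such $r$, so that $r^d\ge n^{1.2}/k^3$. This is where $d\ge3$ is used. Let
$n'=\lceil n^{1.1}\rceil$, and let $Z$ count the markers $x\in[0,r)^d$ with $n\le|C_x|<n'$. Splitting pairs of
such markers according to whether they are in one class gives $EZ^2\le n'r^d+r^{2d}D(r)$. Hence
\[
 P(n\le|C_0|<n')^2\le n'r^{-d}+D(r)\le2n^{-1/20}.
\]
A union bound over $A$ and Lemma \ref{lem:torus} complete the proof.
\end{proof}

\section{Switches and saddle points}\label{sec:switch}

We now construct the environment. Conditioning a continuum model until it becomes independent is familiar
from Voronoi percolation; see \cite{AGMT}. Here the variables left free will be binary perturbations, so small
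and so sparse that each of them usually acts on at most one saddle point.

We write $f$ in two ways as
\[
 f=-u+\sum_zF_z,\qquad F_z=\psi_z+\zeta_z\bar b_z+\gamma\xi_zb_z,
\]
where $F_z=f_{\{z\}}$, the functions $b_z,\bar b_z$ are deterministic, and $\xi_z,\zeta_z$ are standard normals,
independent of each other and of the Gaussian field $\psi_z$. Let $Z_z$ be the normalized sum of the $W_j$ with
$j\in Q_z\setminus\{z\}$, and $b_z^\circ=\cov(f(\cdot),Z_z)$.
\begin{itemize}
\item In the \emph{fine system}, $\gamma=h^{d/2}$, $\xi_z=W_z$, $b_z=q_L(\cdot-z)$, $\zeta_z=Z_z$ and
$\bar b_z=b_z^\circ$.
\item In the \emph{coarse system}, $\gamma$ is a small constant, we split
$Z_z=\gamma\xi_z+(1-\gamma^2)^{1/2}\zeta_z$, and we take $b_z=b_z^\circ$ and $\bar b_z=(1-\gamma^2)^{1/2}b_z^\circ$.
\end{itemize}
The fine system will define $\cE$, and the coarse one is needed to estimate variances. We treat them together.
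In what follows, $\gamma$ is sufficiently small, and constants do not depend on it. In both systems $b_z$ and
$\bar b_z$ are nonnegative, are at least $c$ on $Q_z$, and are $O(e^{-2a|x-z|})$ together with three derivatives.

Give each marker an independent copy $\xi'_z$ of $\xi_z$, and an independent label $t_z$, uniform on $[0,1]$. The
variables attached to different cells are independent. Let
$\|g\|_z=\sup_x\max_{|\alpha|\le3}e^{a|x-z|}|\partial^\alpha g(x)|$, and
\[
 m_z=\bigl\lceil1+\|\psi_z\|_z+C(|\zeta_z|+|\xi_z|+|\xi'_z|)\bigr\rceil,
\]
with $C\ge1$ so large that $\|F_z\|_z\le m_z$. The Sobolev inequality and Gaussian concentration give
$P(m_z\ge t)\le Ce^{-ct^2}$.

Put $\nu=1/(100d)$, let $\vep>0$ be sufficiently small in terms of $d$, and set
\[
 \beta=\gamma^2,\qquad M=\gamma^{-\vep},\qquad\lambda=\gamma^\nu,\qquad\sigma=\gamma M^2 .
\]
A marker $z$ is a \emph{switch} if $t_z\le\beta$. For $p\le\beta$, let $\cF_p$ record all variables, except that for
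$t_z\le p$ it records only the unordered pair $\{\xi_z,\xi'_z\}$. Given $\cF_p$, the bits
$\eta_z=\one\{\xi_z>\xi'_z\}$ with $t_z\le p$ are independent and fair, and $f$ increases in each of them. We write
$E_p=E[\,\cdot\,|\cF_p]$, and $f^z$ for the field with $\xi_z$ and $\xi'_z$ exchanged.

For a smooth function $g$, put
\[
 s_g(x)=|g(x)|+|\nabla g(x)|\one\{x\text{ is not a marker}\},
\]
and call $x$ \emph{singular} for $g$ if $s_g(x)=0$. We will use the following standard fact. Let $g_t$,
$0\le t\le1$, be a smooth nondecreasing family, such that no $g_t$ has a critical zero in a closed set outside of
which $\partial_tg_t=0$. Then the inclusion $\{g_0>0\}\subset\{g_1>0\}$ induces a bijection of components. To see this,
follow the flow of $-\partial_tg_t\nabla g_t/|\nabla g_t|^2$, cut off away from the zero set.

Start from $\cF_\beta$, and reveal the bits of all switches with $m_z>M$. Let $\cQ_0$ be the convex family of fields
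obtained by letting $\xi_z$ range between its two possible values at every unrevealed switch. Any two members of $\cQ_0$
differ by at most $C\gamma M$ in $C^3$. For a switch $z$, let $\Sigma_z$ be the set of points within distance $M$ of $z$
that are singular for some member of $\cQ_0$. Call an unrevealed switch $z$ \emph{regular} if the following hold for every
$g\in\cQ_0$, with $C_1$ a large constant.
\begin{itemize}
\item[(R1)] No other switch is within distance $4M$ of $z$, and $\|g\|_{C^3(B(z,2M))}\le C_1M$.
\item[(R2)] If $\xi_z$ has one of its two extreme values, then $g$ has no singular point in $B(z,2M)$.
\item[(R3)] The diameter of $\Sigma_z$ is at most $\lambda^2$. At a marker in $\Sigma_z$ we have $|\nabla g|\ge\lambda$.
At any other point of $\Sigma_z$, all eigenvalues of $\nabla^2g$ have modulus at least $\lambda$.
\end{itemize}
We now reveal further bits, one at a time. Let $\cQ\subset\cQ_0$ be the family compatible with the bits revealed so far.
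Suppose that some member of $\cQ$ has a singular point $x$ outside all the sets $\Sigma_z$ with $z$ regular. Then reveal the
bit of a nearest unrevealed switch to $x$, taking the first eligible switch in a fixed order. Stop when there is no such
point, or no unrevealed switch. The revealed switches are called \emph{frozen}, and the others \emph{free}. Let $\cE$ be
generated by $\cF_\beta$ and the frozen bits. Every choice depends only on what has already been revealed, so the free bits
are independent and fair given $\cE$.

\begin{lemma}\label{lem:graph}
Given $\cE$, the partition $\Pi$ is induced by bond percolation on a finite graph whose vertices include the markers. Apart
from surely open edges, there is at most one edge for each free switch $z$ with $\Sigma_z\ne\emptyset$, and this edge is open
exactly when $\eta_z=1$.
\end{lemma}

\begin{proof}
We may assume that some switch is free. Let $\cQ$ be the final family and $f_0$ its smallest member. By (R2), all singular
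points of members of $\cQ$ lie in sets $\Sigma_z$ with $z$ free and regular. As vertices take the markers and the components
of $\{f_0>0\}$. Join each marker in $\{f_0>0\}$ to its component by a surely open edge. Now fix a free regular $z$ with
$\Sigma_z\neq\emptyset$, and a point $x_0\in\Sigma_z$. Put $r_0=\lambda^{3/2}$. Note that $Mr_0\ll\lambda$ and
$\sigma\ll\lambda r_0^2$.

Suppose first that $x_0$ is a marker. By (R1) and (R3), $\Sigma_z=\{x_0\}$. Every $g\in\cQ$ increases along the segment of
length $r_0$ from $x_0$ in the direction $\nabla f_0(x_0)$, and is positive at its end. Join $x_0$ to the component of
$\{f_0>0\}$ containing this end, by an edge that is open when $f(x_0)>0$. By (R2), its state depends only on $\eta_z$. Every
marker in $\{f>0\}\setminus\{f_0>0\}$ is of this kind.

Suppose next that $x_0$ is not a marker. Choose orthogonal coordinates $(s,s')$ centered at $x_0$, along the positive and
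negative eigenspaces of $\nabla^2f_0(x_0)$. Let $K_z=\{|s|\le r_0,|s'|\le r_0\}$. On $K_z$, every $g\in\cQ$ is strictly convex
in $s$ and strictly concave in $s'$. Its maximum $g^*(s)$ over $s'$ is attained at an interior point, which depends continuously
on $s$. The function $g^*$ is convex, and $g(s,0)>0$ when $|s|=r_0$.

If the positive eigenspace is trivial, $K_z\cap\{g>0\}$ is convex. Otherwise, each of its components meets the sphere
$\{(s,0):|s|=r_0\}$. So $K_z\cap\{g>0\}$ can be disconnected only if $s$ is one-dimensional. In that case it has one component if
$\min g^*>0$, and otherwise it has two, containing the points $(\pm r_0,0)$. We then join the components of $\{f_0>0\}$ containing
these two points, by an edge that is open when $\min f^*>0$. If $\min g^*=0$, then $g$ has a singular point in $K_z$. Hence, by (R2),
the state of this edge also depends only on $\eta_z$. Edges that are never open are discarded.

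Connections in the graph are clearly connections in $\{f>0\}$. For the converse, note that the sets $K_z$ are disjoint. Take a smooth
$\chi$ with values in $[0,1]$, supported in their interiors, equal to $1$ on each $B(x_0,r_0/2)$, and with $|\nabla\chi|\le C/r_0$. Put
\[
 g_t=f_0+\bigl(t+(1-t)\chi\bigr)(f-f_0).
\]
On $K_z\setminus B(x_0,r_0/2)$ we have $|\nabla g_t|\ge\lambda r_0/4-C\sigma/r_0>0$. Outside the $K_z$, the function $g_t$ agrees with a
member of $\cQ$ and has no critical zero. Therefore two points of $\{f_0>0\}$ that are connected in $\{f>0\}$ are connected in
\[
 \{g_0>0\}\subset\{f_0>0\}\cup\bigcup_z\bigl(\operatorname{int}K_z\cap\{f>0\}\bigr).
\]
By the description of $K_z\cap\{g>0\}$ for $g=f$ and $g=f_0$, each passage through a set $K_z$ can be replaced by a path in $\{f_0>0\}$ or
by an open edge.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:env}(i) and (ii)]
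We take $\cE$ from the fine system. Part (i) is Lemma \ref{lem:graph}. For (ii), note that the labels are independent of $f$. Given the labels,
$E_\beta Y$ and $E_\beta Y'$ are increasing functions of the independent variables $W_j$ and $\xi'_z$, and so they are positively correlated. At
each later step one bit is revealed, and both conditional expectations increase in that bit. Their martingale increments thus have the same sign,
and the covariance can only grow.
\end{proof}

The final lemma of this section says that a switch matters with probability about $\gamma$, and is frozen with a much smaller probability. Let
$R_1=R_0+d$. We say that an event $E$ is \emph{local at $z$, with bound $\pi_E$}, if there are markers $y,y'$ such that its conditional probability
is at most $\pi_E$, given $t_z$ and the variables of all markers outside $B(z,R_1)\cup B(y,R_1)\cup B(y',R_1)$.

\begin{lemma}\label{lem:cover}
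There are families $\mathfrak A_z$ and $\mathfrak B_z$ of events local at $z$, which for different $z$ are translates of one another, with the following
properties. If $z$ is a switch, and $\Sigma_z\ne\emptyset$ or $\Pi(f)\ne\Pi(f^z)$, then an event of $\mathfrak A_z$ occurs. If $z$ is frozen, then an event
of $\mathfrak B_z$ occurs. Furthermore,
\[
 \sum_{E\in\mathfrak A_z}\pi_E^{1/2-\vep}\le\gamma^{1/2-\nu/100},\qquad
 \sum_{E\in\mathfrak B_z}\pi_E^{1/2-\vep}\le\gamma^{1/2+\nu/3}.
\]
\end{lemma}

\begin{proof}
Put $M_y=M+|y-z|$. We use the following events, indexed by markers $y,y'$. In (b) and (d)--(f), these markers are within distance $4M$ of $z$. In (c)--(f) we
also require that the field concerned have $C^3$ norm at most $CM_y$ on $Q_y$, and likewise for $y'$.
\begin{itemize}
\item[(a)] $m_y>M_y$. The bound is $Ce^{-cM_y^2}$.
\item[(b)] $y\ne z$ is a switch. The bound is $\gamma^2$.
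\item[(c)] $s_g(x)\le\gamma^3e^{-a|y-z|/8}$ for some $x\in Q_y$ and $g\in\{f,f^z\}$. The bound is $CM_y^d\gamma^3e^{-a|y-z|/8}$.
\item[(d)] $s_f(x)\le\sigma$ for some $x\in Q_y$. The bound is $CM^d\sigma$.
\item[(e)] The event (d) occurs at a marker with $|\nabla f|\le2\lambda$, or at another point where $\nabla^2f$ has an eigenvalue in $[-2\lambda,2\lambda]$. The
bound is $CM^{2d^2}\sigma\lambda$.
\item[(f)] $s_f(x),s_f(x')\le\sigma$ for some $x\in Q_y$ and $x'\in Q_{y'}$ with $|x-x'|\ge\lambda^2$. The bound is $CM^{2d}\sigma^2\lambda^{-12(d+1)}$.
\end{itemize}
The bounds in (c)--(f) come from Bulinskaya's argument; see \cite{AW}. If $|f|+|\nabla f|\le s$ somewhere in $Q_y$, then $|f|+|\nabla f|\le Cs$ at a point of a grid of
mesh $s/M_y$. By Lemma \ref{lem:jets}(i), this has conditional probability at most $Cs^{d+1}$ at each grid point. Markers are treated directly. For (e), the symmetric
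matrices of norm at most $CM$ with an eigenvalue in $[-3\lambda,3\lambda]$ have measure at most $C\lambda M^{d^2}$. For (f), Lemma \ref{lem:jets}(ii) bounds the joint density
at two grid points by $C\lambda^{-12(d+1)}$.

Let $\mathfrak A_z$ consist of (a), (c) and (d), and let $\mathfrak B_z$ consist of all but (d). The two sums are then as claimed, if $\vep$ is small. To check the covering
properties, assume that no event (a) occurs. Then $m_z\le M$, and all the required $C^3$ bounds hold.

If $\Sigma_z\ne\emptyset$, then (d) occurs. If $\Pi(f)\ne\Pi(f^z)$, some field between $f$ and $f^z$ has a singular point $x$, and $s_f(x)\le C\gamma Me^{-a|x-z|}$. This gives (d)
when $|x-z|\le M$, and (c) otherwise.

Suppose that $z$ is frozen on account of a point $x$. No unrevealed switch was then closer to $x$, and so again $s_f(x)\le C\gamma Me^{-a|x-z|}$. If $|x-z|>M$, this gives (c).
Otherwise $x\in\Sigma_z$, so that $z$ is not regular. Failure of (R1) gives (b), and failure of (R3) gives (e) or (f). If (R1) holds, the other switches change the field on $B(z,2M)$
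by at most $C\gamma Me^{-2aM}$ in $C^1$, so failure of (R2) gives (c).
\end{proof}

\section{The variance of a cluster functional}\label{sec:var}

It remains to prove Proposition \ref{prop:env}(iii). Fix a cluster functional $H$. We write $H(g)$ for $H(\Pi(g))$, and
\[
 \cK=\cK(H),\qquad\ell=\log\log n,\qquad\Delta_z=|H(f)-H(f^z)| .
\]
For a random variable $\Psi$, let $\cD(\Psi)=\sum_zE(\Psi-\Psi^{(z)})^2$, where $\Psi^{(z)}$ is obtained by resampling all variables attached to the cell $Q_z$. The Efron--Stein
inequality \cite{ES} gives $\var\Psi\le\cD(\Psi)$.

\begin{proposition}\label{prop:osc}
There is a constant $\gamma_0>0$ such that, for either system with $\gamma\le\gamma_0$, and all $0<p\le\beta$,
\begin{gather}
 \cD(E_pH)\le\frac{C\ell\cK}{p\gamma^2},\label{eq:D}\\
 E\sum_{z:\,t_z\le p}E_p[\Delta_z]\,E_p\bigl[\Delta_z\one\{z\text{ frozen}\}\bigr]\le C\gamma^{\nu/4}\ell\cK .\label{eq:frozen}
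\end{gather}
\end{proposition}

The idea is to compare the effect of an arbitrary local change in the field with that of the switches. This is in the spirit of \cite{AG}, with Cameron--Martin shifts standing in for local
modifications, as in \cite{Se1,Se2}. The free switches are controlled by Lemma \ref{lem:AKN}. The frozen ones, and large values of the field, contribute only a small multiple of the quantity
being estimated.

\begin{proof}
\emph{Step 1. Oscillations.} For continuous $\varphi$, put $G(\varphi)=-E_pH(f+\varphi)$, which increases with $\varphi$. For an open set $B$, let
\[
 \varphi_{B,t}=e^{-a\dist(\cdot,B)}+t\min\bigl(1,\dist(\cdot,B^c)\bigr),\qquad
 \omega(B)=\lim_{t\to\infty}\bigl[G(\varphi_{B,t})-G(-\varphi_{B,t})\bigr].
\]
Then $\omega(B)$ increases with $B$. It bounds the effect on $G$ of any continuous perturbation whose modulus is smaller than $e^{-a\dist(\cdot,B)}$ outside $B$. Let $B_\rho$ denote a union of at most
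four open balls of radius $\rho$, centered at markers, and define
\[
 \Omega(\rho)=\max\sum_zE\,\omega(z+B_\rho)^2,\qquad\Theta=\sup_{\rho\ge\rho_1}e^{-\alpha\rho^d}\Omega(\rho).
\]
The maximum is over the centers. The constant $\alpha$ will be chosen in Step 5, and then $\rho_1$ is taken large in terms of $\alpha$. Since $H$ is bounded, $\Theta<\infty$. Our aim is to show that
\begin{equation}\label{eq:Theta}
 \Theta\le C\ell\cK\,p^{-1}\gamma^{-1-\nu/50}.
\end{equation}

For a set of markers $I\subset B_\rho$, define $\omega^I$ like $\omega$, with $f-f_I$ in place of $f$. It is independent of the variables of $I$. If $m_I:=\sum_{y\in I}m_y\le\mu$, then
$|f_I|\le\mu e^{-a\dist(\cdot,B_\rho)}$ for all values of the bits. Hence
\begin{equation}\label{eq:dec}
 \omega(B_\rho)\le\omega^I(B_{\rho+C\log2\mu}),\qquad\omega^I(B_\rho)\le\omega(B_{\rho+C\log2\mu}).
\end{equation}
The first inequality also holds with $\omega^{I'}$ on the left, for $I'\subset I$. Since $P(m_I\le C|I|)\ge1/2$, the second inequality and independence give
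\begin{equation}\label{eq:dec2}
 E\,\omega^I(B_\rho)^2\le2E\,\omega(B_{\rho+C\log2|I|})^2 .
\end{equation}

\emph{Step 2. Large values of the field.} Fix $B=B_\rho$, with $\rho\ge\rho_1$ and centers $y_1,\dots,y_4$. Let $\cT$ be the event that
\[
 \sum_{y\in B_{\rho+2\sqrt\rho}}m_y^2\le C_2\rho^d,\qquad
 m_y\le\bigl(\rho+\dist(y,B)\bigr)^d\ \text{ for all }y\notin B_{\rho+2\sqrt\rho}.
\]
We fix $C_2$ so that, for $\mu>C_2\rho^d$, the first sum equals $\mu$ with probability at most $e^{-c\mu}$. Decompose $\cT^c$ according to the value $\mu$ of this sum, or of an offending $m_y$. Apply
\eqref{eq:dec} and \eqref{eq:dec2} to the cells involved, and sum over the translates of $B$. The contribution of $\cT^c$ to $\Omega(\rho)$ is at most
\begin{equation}\label{eq:wild}
 C\sum_{\mu>C_2\rho^d}e^{-c\mu}\,\Omega(\rho+2\sqrt\rho+C\log\mu)
 +C\sum_{\mu>\rho^d}\mu e^{-c\mu^2}\,\Omega(\mu^{1/d}+C\log\mu)
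 \le\tfrac14e^{\alpha\rho^d}\Theta .
\end{equation}
The last inequality holds for large $\rho_1$, because $(\rho+2\sqrt\rho+C\log\mu)^d\le\rho^d+C\mu^{1-1/(2d)}$ in the first sum.

\emph{Step 3. Reduction to switches.} Constants in this step do not depend on $\alpha$. On $\cT$, the vector $(m_y,\,y\in B_{\rho+\sqrt\rho})$ takes at most $e^{C\rho^d}$ values. Fix one of them, and
let $\cT'$ be the corresponding part of $\cT$. For markers $x$ and $i\le4$, put
\[
 v^i_x=C_3\sum_{y\in B(y_i,\rho+\sqrt\rho)}m_ye^{-a|x-y|},\qquad\varphi_i=\sum_xv^i_x\bar b_x,\qquad\varphi=\sum_i\varphi_i .
\]
If $C_3$ is large, then on $\cT'$ we have $\varphi>|f|$ on $B$ for all values of the bits, and $\varphi\ge e^{-a\dist(\cdot,B)}$ everywhere. Since $H$ depends only on the excursion set,
\[
 \omega(B)\le G(\varphi)-G(-\varphi)=\sum_iJ_i,\qquad
 J_i=G(\tilde\varphi_i+\varphi_i)-G(\tilde\varphi_i-\varphi_i),
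\]
where $\tilde\varphi_i=\sum_{l<i}\varphi_l-\sum_{l>i}\varphi_l$.

Fix the labels, and regard $G(0)$ as a function $\mathsf g$ of the finite vector $\mathsf w$ of all standard Gaussian coordinates, whose density we denote by $\phi$. Adding $\varphi_i$ to the field amounts to shifting
the coordinates $\zeta$ by $v^i$. Since $\mathsf g$ increases in this direction, its distributional derivative $\partial_{v^i}\mathsf g$ is a positive measure. By Fubini's theorem, for Borel $\Phi\ge0$,
\[
 \int\Phi(\mathsf w)\bigl[\mathsf g(\mathsf w+v^i)-\mathsf g(\mathsf w-v^i)\bigr]d\mathsf w
 =\int\!\!\int_{-1}^1\Phi(\mathsf w-sv^i)\,ds\;\partial_{v^i}\mathsf g(d\mathsf w).
\]
On $\cT'$ we have $\sum_x(v^i_x)^2+\sum_xv^i_x|\zeta_x|\le C\rho^d$ for each $i$. So shifting a point of $\cT'$ by $\sum_ls_lv^l$, with $|s_l|\le1$, changes $\phi$ by a factor of at most $e^{C\rho^d}$. It follows that
\begin{equation}\label{eq:shift}
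 \int_{\cT'}J_i^2\,\phi\,d\mathsf w\le e^{C\rho^d}\int J^*\phi\;\partial_{v^i}\mathsf g(d\mathsf w),
 \qquad J^*=G(2\varphi_i)-G(-2\varphi_i).
\end{equation}
We have $\varphi_i\le\sum_z\kappa_zb_z$, where $\kappa_z=e^{C\rho-a|z-y_i|}$. Since $\mathsf g$ increases with the field, $\partial_{v^i}\mathsf g\le\gamma^{-1}\sum_z\kappa_z\partial_z\mathsf g$ as measures, where
$\partial_z$ shifts $\xi_z$ and $\xi'_z$ together. Also, $J^*\le\omega(B(y_i,\rho+3\sqrt\rho))$ if $\rho_1$ is large. By \eqref{eq:dec}, for every $z$,
\[
 J^*\le\tilde\omega_z(m_z),\qquad
 \tilde\omega_z(m):=\omega^{\{z\}}\bigl(B(y_i,\rho')\cup B(z,\rho')\bigr),\quad\rho'=\rho+3\sqrt\rho+C\log2m .
\]
The function $\tilde\omega_z(\cdot)$ is nondecreasing, and does not depend on the variables of $z$.

Let $\mathsf g_z(\xi_z)$ be the value of $\mathsf g$ when $t_z>p$. For $t_z\le p$, we have $\mathsf g=(\mathsf g_z(\xi_z)+\mathsf g_z(\xi'_z))/2$ and $E_p\Delta_z=|\mathsf g_z(\xi_z)-\mathsf g_z(\xi'_z)|$. The last
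difference is the integral of $d\mathsf g_z(s)$ over the points $s$ between $\xi_z$ and $\xi'_z$. For $s\ge0$, the standard normal density at $s$ is at most $C(1+s)P(\xi_z>s,\xi'_z<0)$. On this event
$m_z\ge1+s$, the value of $m_z$ is at least its value at $\xi_z=s$, and $|\xi'_z|$ has its usual law. The case $s<0$ is symmetric. Therefore, after averaging over the labels,
\[
 E\int J^*\phi\;\partial_z\mathsf g(d\mathsf w)
 \le CE\bigl[U_z|\mathsf g_z(\xi_z)-\mathsf g_z(\xi'_z)|\bigr]
 =\frac CpE\bigl[U_z\Delta_z\one\{t_z\le p\}\bigr],
\]
where $U_z=m_z\tilde\omega_z(m_z)$ is $\cF_p$-measurable.

Sum over the translates of $B$, collecting the terms with the same offset $y_i-z$. With \eqref{eq:wild} and \eqref{eq:shift}, this gives
\begin{equation}\label{eq:red}
 \Omega(\rho)\le\tfrac14e^{\alpha\rho^d}\Theta+\frac{e^{C_4\rho^d}}{p\gamma}\max E\sum_{z:\,t_z\le p}U_z\Delta_z .
\end{equation}
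Here the maximum is over the offset of the second ball in the definition of $U_z$, and $C_4$ does not depend on $\alpha$.

\emph{Step 4. Local events.} Let $E_z$ be the translates of a local event with bound $\pi$. We claim that, with all sums over $\{z:t_z\le p\}$,
\begin{equation}\label{eq:local}
\begin{aligned}
 E\sum U_z^2\one_{E_z}&\le Cp\,\pi^{1-2\vep}e^{1.1\alpha\rho^d}\Theta,\\
 E\sum U_z\Delta_z\one_{E_z}&\le Cp\,\pi^{1-2\vep}e^{0.55\alpha\rho^d}\Theta,\\
 E\sum\bigl(E_p[\Delta_z\one_{E_z}]\bigr)^2&\le Cp\,\pi^{1-2\vep}\Theta .
\end{aligned}
\end{equation}
Let $I$ be the set of markers in the three balls of radius $R_1$ associated with $E_z$. Their centers, together with the other center in $U_z$, will be the four centers of the sets $B_r$. Given $t_z$ and the variables outside
$I$, the event $E_z\cap\{m_I=\mu\}$ has probability at most $\pi_\mu=\min(\pi,Ce^{-c\mu^2})$. On $\{m_I=\mu\}$,
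\[
 U_z\le\bar U_z:=\mu\,\omega^I(B_{\rho+3\sqrt\rho+C\log2\mu}),\qquad
 \Delta_z\le\bar\Delta_z:=H(f-f_I-\varphi)-H(f-f_I+\varphi),
\]
where now $\varphi=\mu e^{-a\dist(\cdot,I)}$. Both bounds depend only on the variables outside $I$. Moreover, $\bar U_z$ is $\cF_p$-measurable, and $E_p\bar\Delta_z\le\omega^I(B_{R_1+C\log2\mu})$. By \eqref{eq:dec2}, with
$\Lambda_\mu=C\exp(C(\log2\mu)^d)$,
\begin{equation}\label{eq:bars}
 \sum_zE\bar U_z^2\le\Lambda_\mu e^{1.1\alpha\rho^d}\Theta,\qquad\sum_zE(E_p\bar\Delta_z)^2\le\Lambda_\mu\Theta .
\end{equation}
Furthermore, $\sum_\mu(\pi_\mu\Lambda_\mu)^{1/2}\le C\pi^{1/2-\vep}$. The first two bounds in \eqref{eq:local} follow, since $E[\bar U_z\bar\Delta_z]=E[\bar U_zE_p\bar\Delta_z]$.

For the third, $E_p$ is an average over sets of exchanges $\xi_y\leftrightarrow\xi'_y$, each of which preserves the law of the variables of $I$. By Minkowski's inequality, the $L^2$ norm of
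$\one\{t_z\le p\}E_p[\Delta_z\one_{E_z}\one\{m_I=\mu\}]$ with respect to these variables is at most $(p\pi_\mu)^{1/2}E_p\bar\Delta_z$. Summing over $\mu$ proves the claim.

\emph{Step 5. Conclusion.} Split the sum in \eqref{eq:red} into frozen and free switches. By Lemma \ref{lem:cover} and \eqref{eq:local}, the frozen ones contribute at most $Cp\gamma^{1+2\nu/3}e^{0.55\alpha\rho^d}\Theta$.

For the free ones, condition on $\cE$ and $\cF_p$, and use the graph of Lemma \ref{lem:graph}, with the edges of known state contracted or deleted. Give weight $0$ to clusters without markers. For a free $z$, the variable $\Delta_z$
does not depend on $\eta_z$, and it vanishes unless $z$ carries an edge. When that edge is closed, $\Delta_z$ vanishes unless the edge joins distinct clusters $C,C'$, and then $\Delta_z\le\min(w(C),w(C'))$. By Lemma \ref{lem:AKN}, followed
by Lemma \ref{lem:cover} and \eqref{eq:local}, the free switches contribute at most
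\[
 C\Bigl(\ell\cK\,E\sum_{z:\,t_z\le p}U_z^2\one\{\Sigma_z\ne\emptyset\}\Bigr)^{1/2}
 \le C\bigl(\ell\cK\,p\gamma^{1-\nu/50}\Theta\bigr)^{1/2}e^{0.55\alpha\rho^d}.
\]
Choose $\alpha=3C_4$. Dividing \eqref{eq:red} by $e^{\alpha\rho^d}$ and taking the supremum over $\rho$, we obtain
\[
 \Theta\le\bigl(\tfrac14+C\gamma^{2\nu/3}\bigr)\Theta+C\bigl(\ell\cK\,p^{-1}\gamma^{-1-\nu/50}\Theta\bigr)^{1/2}.
\]
For small $\gamma$ this gives \eqref{eq:Theta}.

If $m_z\le\mu$ both before and after the variables of $z$ are resampled, then $E_pH$ changes by at most $\omega^{\{z\}}(B(z,C\log2\mu))$. As in \eqref{eq:bars}, it follows that $\cD(E_pH)\le C\Theta$, which gives \eqref{eq:D}. Finally, use
the Cauchy--Schwarz and Minkowski inequalities, Lemma \ref{lem:cover} and the last line of \eqref{eq:local}. They bound the left side of \eqref{eq:frozen} by $Cp\gamma^{1+\nu/3-\nu/100}\Theta$, and \eqref{eq:frozen} follows from \eqref{eq:Theta}.
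\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:env}(iii)]
Put the two systems on one probability space, with independent labels and spare variables, and use $\gamma_0$ in the coarse one. From now on $\gamma=h^{d/2}$ and $\beta=\gamma^2$ refer to the fine system.

Let $\Psi$ be either $H$ or $E_\beta^{\rm fine}H$. For $0\le p\le1$, let $\Psi_p$ be obtained from $\Psi$ by integrating out the coarse variables $\xi_z$ whose coarse labels satisfy $t_z\le p$. Reveal all other variables first, and then the coarse
$\xi_z$ in decreasing order of their labels. This gives
\[
 \var\Psi=\var\Psi_1+\int_0^1\sum_zE\bigl[\var_{\xi_z}\Psi_p\bigm|t_z>p\bigr]\,dp .
\]
By Jensen's inequality the integrand is nonincreasing, and it is at most $\cD(\Psi_p)$ for $p\le1/2$. A conditional expectation that discards information separately in each cell does not increase $\cD$. Hence $\var\Psi_1\le\cD(\Psi_p)$ for all $p$.
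For the same reason, if $p\le\gamma_0^2$, then $\cD(\Psi_p)$ is bounded by both $\cD(\Psi)$ and $\cD(E_p^{\rm coarse}H)$. By \eqref{eq:D} for the coarse system,
\[
 \var\Psi\le C\int_0^1\min\bigl(\ell\cK/p,\ \cD(\Psi)\bigr)\,dp .
\]
Now $\cD(H)\le4L^{3d}$, while $\cD(E_\beta^{\rm fine}H)\le C\gamma^{-4}\ell\cK$ by \eqref{eq:D} for the fine system. Since $\log(1/\gamma)\le C\ell$, we conclude that
\begin{equation}\label{eq:last}
 \var H\le C\ell\cK\log n,\qquad\var E_\beta^{\rm fine}H\le C\ell^2\cK .
\end{equation}

It remains to account for the frozen bits, and we now use only the fine system. Revealing the bits in decreasing order of their labels gives
\[
 E\var(H|\cF_\beta)=\frac14\int_0^\beta E\sum_{z:\,t_z\le p}(E_p\Delta_z)^2\,\frac{dp}p .
\]
The same calculation given $\cE$, followed by Jensen's inequality, gives
\[
 E\var(H|\cE)\ge\frac14\int_0^\beta E\sum_{z:\,t_z\le p}\bigl(E_p[\Delta_z\one\{z\text{ free}\}]\bigr)^2\,\frac{dp}p .
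\]
The difference of the left sides is $\var E[H|\cE]-\var E_\beta H$. The range $p\le L^{-3d}$ contributes at most $1$ to the first integral. On the remaining range we subtract and use \eqref{eq:frozen}, to find
\[
 \var E[H|\cE]\le\var E_\beta H+1+C\gamma^{\nu/4}\ell\cK\log n .
\]
Since $C_*$ is large, $\gamma^{\nu/4}\log n\le1$. Together with \eqref{eq:last}, this proves the proposition, and so completes the proofs of Theorems \ref{thm:finite} and \ref{thm:main}.
\end{proof}

\end{document}
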